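# Deformations of skein algebras of closed surfaces: the genus two DAHA is universal and has no analogue in higher genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the formal deformations of the Kauffman bracket skein algebra of a closed surface of genus $g\ge2$, at every parameter $A$ that is not a root of unity. For $g=2$ the universal deformation is the genus two double affine Hecke algebra of Arthamonov and Shakirov. For $g\ge3$ every deformation comes from changing $A$, so there is no Macdonald deformation in higher genus. We also prove that these skein algebras are simple and that all their derivations are inner.

## 1. Introduction

Let $K$ be a field of characteristic zero, and suppose $A\in K^\times$ is not a root of unity. The generic case $K=\mathbb C(A)$ is allowed. Let $S=S_A(\Sigma_g)$ be the Kauffman bracket skein algebra over $K$ of the closed oriented surface of genus $g$.

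### What was known

In genus one, $S$ is the $\mathbb Z/2$-invariant part of a quantum torus [FG], and it deforms to Cherednik's spherical double affine Hecke algebra (DAHA). Oblomkov [Ob] proved that the Morita equivalent crossed product has five-dimensional $HH^2$, and that its universal deformation is the DAHA of type $C^\vee C_1$. See [Gr] for type $C^\vee C_n$.

In genus two, Arthamonov and Shakirov [AS] defined an algebra of difference operators with parameters $q,t$. Cooke and Samuelson [CS] identified its specialization $q=t=A^4$ with $S$. Arthamonov [Ar] proved that the family is flat, and raised the problem of classifying the flat deformations of surface skein algebras.

To my knowledge, no classification, and no upper bound on $HH^2(S)$, was known for any $g\ge2$. In particular it was open whether a $(q,t)$-deformation exists for $g\ge3$. That question motivated the recent paper [Gu].

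### Results

The genus two DAHA depends on $t$ only through
$$\tau=(t/q)^{1/2}+(q/t)^{1/2},\qquad q=A^4 .$$
We denote it by $\mathcal A_{A,\tau}$, so that $\mathcal A_{A,2}=S_A(\Sigma_2)$; see §7.

**Theorem A.** *Let $g\ge2$. The algebra $S$ is simple, $HH^0(S)=K$, $HH^1(S)=0$, and*
$$\dim HH^2(S)=\begin{cases}2,&g=2,\\ 1,&g\ge3.\end{cases}$$
*A basis of $HH^2(S)$ is given by the first-order variation of $A$ and, for $g=2$, that of $\tau$.*

Let $(C,\mathfrak m)$ be a complete Noetherian local $K$-algebra with residue field $K$. A *deformation* of $S$ over $C$ is a compatible system of flat $C/\mathfrak m^n$-algebras whose first term is identified with $S$. An *equivalence* is an isomorphism reducing to the identity of $S$. We impose no filtration, presentation or mapping class group symmetry.

**Theorem B.**

1. *For $g\ge3$, every deformation of $S$ over $C$ is equivalent to $S_{A'}(\Sigma_g)$ for a unique $A'\in A+\mathfrak m$.*
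2. *For $g=2$, every deformation of $S$ over $C$ is equivalent to $\mathcal A_{A',\tau}$ for unique $A'\in A+\mathfrak m$ and $\tau\in2+\mathfrak m$.*

Together with Oblomkov's theorem, this classifies the formal deformations for all closed surfaces of positive genus, away from roots of unity. In particular, suppose $g\ge3$ and a flat $(q,t)$-family specializes to the skein algebra at $t=q$. Then, to all orders in $t-q$, the family is the skein algebra with a reparametrized $q$.

### Method

We localize along the curves of a pants decomposition. A matrix algebra over $S$ then becomes a twisted crossed product of the function field of a torus. We show that deformations are determined in codimension one on this torus.

The twisting cocycle vanishes along certain divisors, called walls, and a deformation can only move these zeros. Every wall has a symmetry reversing its normal direction. A simple zero therefore cannot move, whereas a double zero can split symmetrically. The zeros are double exactly when two pairs of pants have the same three boundary curves, that is, in genus two.

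The localization follows Detcherry and Santharoubane [DS]. The matrix algebra is modelled on Webster's flag orders [We]. Working in codimension one is familiar from [GKV, BFN]; see [AlS] for the link between skein algebras and Coulomb branches. The exceptional role of genus two parallels the extra flavour symmetry of the genus two gauge theory [HM].

The computer-assisted results of [Ar] are used only in §7, to realize the second class in genus two.

For a field extension $K'/K$, the map $HH^i(S)\otimes K'\to HH^i(S\otimes K')$ is injective. The classes in Theorem A are defined over $K$, and simplicity descends. So in proving Theorem A **we assume that $K$ is algebraically closed and uncountable.**

## 2. The skein algebra as a bimodule

Put $v=A^2$. Let $\Gamma\subset\mathbb R^2$ be a circle with $g-1$ parallel chords, and let $E$ be its edge set. A *face* $f$ means a bounded face, identified with its set of edges. The trivalent graph $\Gamma$ has no loops, and every edge lies in a face. The faces are simple cycles and form a basis of $H_1(\Gamma;\mathbb Z/2)$.

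We write $a,b,c$ for the edges at a vertex. Each such triple occurs at exactly $r$ vertices, where
$$r=2\ \text{ if } g=2,\qquad r=1\ \text{ if } g\ge3 .$$

Let $\Sigma_g$ bound a regular neighbourhood $H\subset\mathbb R^3$ of $\Gamma$ that is symmetric about the plane. Let $\alpha_e$ be the meridian of the edge $e$, and let $\beta_f$ be the component of $\Sigma_g\cap\mathbb R^2$ inside the face $f$. Reflection in the plane, combined with reversal of the thickening interval, gives a $K$-linear anti-involution $*$ of $S$. It fixes all $\alpha_e$ and $\beta_f$.

The next lemma is due to Santharoubane [Sa] for generic $A$.

**Lemma 2.1.** *The curves $\alpha_e,\beta_f$ generate the skein algebra over any commutative ring in which $A$ and $A^8-1$ are units.*

*Proof.* If two curves meet once, the images of one under the two Dehn twists about the other are linear combinations of their two products. Our curves pairwise meet at most once and include the Lickorish curves. So the subalgebra they generate is invariant under the mapping class group, and it contains every nonseparating curve.

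An essential separating curve $\gamma_0$ lies in a four-holed sphere with nonseparating boundary curves, made of one pair of pants on each side. By [BP],
$$A^2\gamma\gamma'-A^{-2}\gamma'\gamma=(A^4-A^{-4})\gamma_0+(\text{a polynomial in the boundary curves}).$$
Here $\gamma,\gamma'$ realize the other two partitions of the four holes into pairs, so they are nonseparating. ∎

Let $\mathcal O=K[x_e^{\pm1}:e\in E]$, with fraction field $F$ and spectrum $\mathbb T$. Let $s_e$ invert $x_e$, and let $W\cong(\mathbb Z/2)^E$ be generated by the $s_e$. We identify $R=\mathcal O^W$ with $K[\alpha_e:e\in E]\subset S$ by
$$\alpha_e=-(x_e+x_e^{-1}).$$
Put
$$\Lambda=\{\lambda\in\mathbb Z^E:\lambda_a+\lambda_b+\lambda_c\text{ is even at every vertex}\},\qquad T_\lambda(x_e)=v^{\lambda_e}x_e .$$
Let $G=\Lambda\rtimes W\subset\operatorname{Aut}\mathcal O$. It is the disjoint union of the double cosets $WT_mW$ for $m\in\Lambda^+=\Lambda\cap\mathbb N^E$.

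We also write $e$ for a standard basis vector of $\mathbb Z^E$, and put $m_f=\sum_{e\in f}e$. The vectors in the orbits $Wm_f$ generate $\Lambda$. Indeed, they generate it modulo $2\mathbb Z^E$, and $m_f-s_em_f=2e$ for $e\in f$.

On an $\mathcal O$-bimodule, $x_e$ denotes left multiplication and $x'_e$ denotes right multiplication by $x_e$. For $m\in\Lambda^+$, let $P_{m,e}$ be the product of the distinct factors among the four expressions $x'_e-v^{\pm m_e}x_e^{\pm1}$.

**Lemma 2.2.** *The $R$-bimodule $S$ has an increasing filtration with associated graded $\bigoplus_{m\in\Lambda^+}S_m$, where*
$$B_m:=\mathcal O\otimes_RS_m\otimes_R\mathcal O\cong(\mathcal O\otimes\mathcal O)/(P_{m,e}:e\in E).\tag{1}$$
*Moreover $S_0=R$, and $R\beta_fR\cong S_{m_f}$ with $\beta_f$ corresponding to $1$ in (1).*

*Proof.* We use the multicurve basis and Dehn–Thurston coordinates [PH], as in [PS]. The vector $m$ of geometric intersection numbers with the $\alpha_e$ ranges over $\Lambda^+$. The multicurves with given $m$ are parametrized by a twist in $\mathbb Z$ for each $e$ with $m_e>0$, and by a number of copies of $\alpha_e$ for each $e$ with $m_e=0$. Filter by $\sum m_e$, and let $S_m$ be the span of these multicurves in the associated graded.

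Suppose $m_e>0$. In a product with $\alpha_e$, every mixed resolution of the $m_e$ crossings has a turnback. This lowers $m_e$ by a positive even number and raises no other intersection number. The two uniform resolutions change the twist by $\pm1$.

So left and right multiplication by $\alpha_e$ on $S_m$ are
$$\alpha=A^{m_e}X+A^{-m_e}X^{-1},\qquad \alpha'=A^{-m_e}X+A^{m_e}X^{-1},$$
where $X$ is a unit shift of the twist. Since $v^{2m_e}\ne1$, the ring $K[X^{\pm1}]$ is free over $K[\alpha]$ with basis $1,\alpha'$. Writing $\alpha=-(x+x^{-1})$, the quadratic equation of $\alpha'$ has roots $-(v^{\pm m_e}x+v^{\mp m_e}x^{-1})$.

For $m_e=0$ we have $\alpha=\alpha'$. Taking the tensor product over $e$ and extending scalars gives (1). For $m=m_f$ there are no mixed resolutions, which gives the last assertion. ∎

## 3. A matrix algebra and its localizations

Put $\Delta_e=x_e-x_e^{-1}$ and $\partial_e=\Delta_e^{-1}(1-s_e)$. Write $\Delta,\partial$ for the products over $E$, and $\Delta_f,\partial_f$ for the products over a face $f$.

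The $R$-module $\mathcal O$ is free, and the form $\partial(pp')$ on it is perfect: in one variable, its Gram determinant in the basis $1,x$ is $-1$. Define
$$B=\mathcal O\otimes_RS\otimes_R\mathcal O,\qquad (p_1\otimes z\otimes p_2)(p_3\otimes z'\otimes p_4)=p_1\otimes z\,\partial(p_2p_3)\,z'\otimes p_4 .$$
Dual bases identify $B$ with $\operatorname{Mat}_{|W|}(S)$. By Morita invariance, it suffices to prove Theorem A for $B$.

The subalgebra $N=B_0=\operatorname{End}_R(\mathcal O)$ contains $\mathcal O$ and $W$. It has the left $\mathcal O$-basis $\prod_{e\in I}\partial_e$, $I\subset E$. The formula $(p\otimes z\otimes p')^*=p'\otimes z^*\otimes p$ extends $*$ to $B$. This extension fixes $\mathcal O$, and $s_e^*=-s_e$. By (1), $B$ is a free left $\mathcal O$-module with a basis containing $1$.

Right multiplication by $p\in\mathcal O$ on the free left module $B_m$ has determinant $\prod_{w\in WT_mW}w(p)$. Together with $*$, this shows that every $G$-stable multiplicative subset of $\mathcal O\setminus0$ is an Ore set of regular elements of $B$.

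Let $L=F\otimes_{\mathcal O}B$ be the full localization. By (1), each joint eigenvalue $(w(x_e))_e$, $w\in G$, of the operators $x'_e$ occurs exactly once in $L$. Hence
$$L=\bigoplus_{w\in G}L_w,\qquad L_w=\{z: zp=w(p)z\text{ for all }p\in F\},\qquad\dim_FL_w=1 .$$
This is an algebra grading, with $L_1=F$ and $L_w^*=L_{w^{-1}}$.

**Proposition 3.1.** *There are elements $\pi_f\in B\cap L_{T_{m_f}}$ such that $B$ is generated by $N$ and the $\pi_f$, and*
$$\pi_f\pi_f^*=\prod\big(vx_ax_b+(vx_ax_b)^{-1}-x_c-x_c^{-1}\big).\tag{2}$$
*The product is over the vertices of $f$, labelled so that $a,b\in f$ and $c\notin f$.*

*Proof.* Write $m=m_f$ and $\hat\beta=1\otimes\beta_f\otimes1$. Define $\pi_f=Q_f\cdot\hat\beta$, where
$$Q_f=\prod_{e\notin f}(x'_e-x_e^{-1})\prod_{e\in f}\frac{(x'_e-v^{-1}x_e)(x'_e-vx_e^{-1})(x'_e-v^{-1}x_e^{-1})}{(v^2-1)x_e}.$$
The element $\hat\beta$ has components only in degrees $WT_mW$, and $Q_f$ kills all of them except the one of degree $T_m$. For $x'=T_m(x)$ we have $Q_f=\Delta(x)\Delta_f(x')$. Thus
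$$\pi_f=\Delta\,\hat\beta_{T_m}\,\Delta_f .\tag{3}$$

*Generation.* Let $W_f=\langle s_e:e\in f\rangle$. Each element of $WT_mW$ is uniquely $wT_mw'$ with $w\in W$ and $w'\in W_f$. Both $\hat\beta$ and $\partial\pi_f\partial_f$ are supported on this double coset, are left $W$-invariant, and transform by the sign under $W_f$ on the right. By (3) their $T_m$-components agree, so $\hat\beta=\partial\pi_f\partial_f$. By Lemma 2.1, $N$ and the elements $\hat\beta$ generate $B$.

*Formula (2).* We use the standard recoupling theory of [MV]. The skein module $V$ of $H$ has a basis $\Gamma_n$ indexed by the admissible colourings $n\in\mathbb N^E$. The ring $R$ acts on $\Gamma_n$ by evaluation at $\zeta_n=(v^{n_e+1})_e$.

Write $\beta_f\Gamma_n=\sum\beta_{n\to n'}\Gamma_{n'}$. Absorption of Jones–Wenzl projectors gives $\beta_{n\to n+m}=1$. The fusion and triangle formulas show that $\beta_{n\to n'}\|n'\|$ is symmetric in $n,n'$, where
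$$\|n\|=\prod_{\text{vertices}}(-1)^s\frac{[s+1]!\,[s-n_a]!\,[s-n_b]!\,[s-n_c]!}{[n_a]!\,[n_b]!\,[n_c]!}\ \prod_{e}\frac{(-1)^{n_e}}{[n_e+1]} .$$
Here $s=(n_a+n_b+n_c)/2$ and $[k]=(v^k-v^{-k})/(v-v^{-1})$. Therefore
$$\beta_{n+m\to n}=\frac{\|n+m\|}{\|n\|}=\frac{\prod_{\text{vertices of }f}[s+2][s-n_c+1]}{\prod_{e\in f}[n_e+1][n_e+2]} .$$

The $B$-module $\mathcal O\otimes_RV$ has one-dimensional $\mathcal O$-weight spaces, with weights in the orbits $W\zeta_n$. Let $\psi_n$ be the component of $1\otimes\Gamma_n$ of weight $\zeta_n$. The coefficient of $\psi_{n'}$ in $\hat\beta\psi_n$ is $\beta_{n\to n'}/\Delta(\zeta_n)$.

The element $\pi_f^*$ maps $\psi_n$ to a multiple of $\psi_{n+m}$, and $\pi_f$ maps it back. By (3), $\pi_f\pi_f^*\in B\cap F=\mathcal O$ acts on $\psi_n$ by
$$\frac{\big(\Delta(\zeta_n)\Delta_f(\zeta_{n+m})\big)^2}{\Delta(\zeta_n)\Delta(\zeta_{n+m})}\,\beta_{n+m\to n}=\Delta_f(\zeta_n)\Delta_f(\zeta_{n+m})\,\beta_{n+m\to n}.$$
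This equals $\prod(v-v^{-1})^2[s+2][s-n_c+1]$, which is the right side of (2) at $\zeta_n$. The points $\zeta_n$ are Zariski dense. ∎

By (2) and the grading, each $\pi_f$ is a unit of $L$. Since $W$ and the $T_{m_f}$ generate $G$, every nonzero homogeneous element of $L$ is a unit.

## 4. Walls, mirrors and simplicity

Consider the functions $y=v^kx^\chi$, where $k$ is odd and $\chi=\pm a\pm b\pm c$ for a vertex. The group $G$ permutes them. Define the *sign* of $y$ to be the sign of $k$.

A *wall* is a prime divisor $D_y=\{y=1\}$; it determines $y$ up to inversion. The wall $D_y$ *separates* $w,w'\in G$ if $w^{-1}y$ and $w'^{-1}y$ have opposite signs. Thus each wall divides $G$ into two nonempty sides.

Let $\ell(w,w')$ be the sum of the finitely many walls separating $w$ and $w'$. It is $G$-equivariant and depends only on the cosets $wW$ and $w'W$.

**Proposition 4.1.** *There are nonzero $u_w\in B\cap L_w$ with $\operatorname{div}(u_wu_w^*)=r\,\ell(1,w)$. They are unique up to $\mathcal O^\times$, and we may take $u_w=w$ for $w\in W$ and $u_{T_{m_f}}=\pi_f$. They satisfy*
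$$u_wu_{w'}=\sigma(w,w')\,u_{ww'},$$
*where $\operatorname{div}\sigma(w,w')$ is $r$ times the sum of the walls that separate $w$ from both $1$ and $ww'$.*

*Proof.* For nonzero $u\in L_w$ put $\nu(u)=\operatorname{div}(uu^*)$. Then
$$\nu(uu')=\nu(u)+w\nu(u'),\qquad \nu(pu)=2\operatorname{div}p+\nu(u)\quad(p\in F^\times).$$
We have $\nu(s_e)=0$. The walls separating $1$ and $T_{m_f}$ are $vx_ax_bx_c^{\pm1}=1$, for the vertices of $f$. So (2) says that $\nu(\pi_f)=r\,\ell(1,T_{m_f})$.

Let $u$ be a word in the $s_e$ and $\pi_f$ whose initial segments have degrees $1=w_0,w_1,\dots,w_j=w$. Then $\nu(u)=r\sum_i\ell(w_{i-1},w_i)$. Hence $\nu(u)-r\ell(1,w)$ is twice an effective divisor supported on walls.

Since $\mathcal O$ is factorial, there is $u_w\in L_w$ with $\nu(u_w)=r\ell(1,w)$, unique up to $\mathcal O^\times$. Moreover $u=pu_w$ with $p\in\mathcal O$, and $p$ vanishes only along the walls that the word crosses at least twice.

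Fix a wall $D_y$ with $y=v^kx^\chi$ and $k>0$. Write $w=T_\lambda w'$ with $w'\in W$, and express $\lambda$ as a sum of vectors from the orbits $Wm_f$. Put first the summands that increase $k-\langle\chi,\cdot\rangle$. The corresponding word in $W$-conjugates of the $\pi_f$ crosses $D_y$ at most once.

So the coordinates of $u_w$ in an $\mathcal O$-basis of $B$ have no pole along any divisor, and $u_w\in B$. Finally,
$$2\operatorname{div}\sigma(w,w')=r\big(\ell(1,w)+\ell(w,ww')-\ell(1,ww')\big).\qquad∎$$

A *mirror* is a divisor $x_e=\pm v^k$ with $k\in\mathbb Z$. If $w\ne1$ fixes a prime divisor pointwise, then $w$ inverts exactly one variable, so $w=T_{je}s_e$. Here $j$ is even, because $\Gamma$ has no loops. So the divisor is a mirror and $w$ is the reflection in it. Since every edge lies in a face, every mirror is a $\Lambda$-translate of some $x_e=\pm1$.

From now on an *orbit* $\mathfrak o$ is a $G$-orbit of prime divisors of $\mathbb T$. Let $\mathcal O_D$ be the local ring of $D$, and put $\mathcal O_{\mathfrak o}=\bigcap_{D\in\mathfrak o}\mathcal O_D$. Since $K$ is uncountable, countable prime avoidance shows that $\mathcal O_{\mathfrak o}$ is a principal ideal domain whose maximal ideals correspond to the $D\in\mathfrak o$.

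Let $B_{\mathfrak o}=\mathcal O_{\mathfrak o}B$ be the corresponding Ore localization. We will use the following facts.

- **(L1)** The map $L/B\to\bigoplus_{\mathfrak o}L/B_{\mathfrak o}$ is injective, because $B$ is free over $\mathcal O$.
- **(L2)** The algebra $B_{\mathfrak o}$ is generated by $\mathcal O_{\mathfrak o}$, the $u_w$ and the $\partial_e$.
- **(L3)** If $\mathfrak o$ does not consist of mirrors, then $\Delta$ is a unit of $\mathcal O_{\mathfrak o}$, so $B_{\mathfrak o}=\bigoplus_w\mathcal O_{\mathfrak o}u_w$.
- **(L4)** If $\mathfrak o$ does not consist of walls, the $u_w$ are units of $B_{\mathfrak o}$.
- **(L5)** In all cases $B_{\mathfrak o}\cap L_w=\mathcal O_{\mathfrak o}u_w$. This follows from (L3), or from (L4) and $B_{\mathfrak o}\cap F=\mathcal O_{\mathfrak o}$.

**Proposition 4.2.** *The algebra $B$ is simple. Consequently, a $B$-bimodule that is torsion as a left $\mathcal O$-module has no nonzero central element.*

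*Proof.* Let $J\neq0$ be an ideal. Acting by $\mathcal O\otimes\mathcal O$, we can kill all but one component of a nonzero element of $J$. So $J$ contains a homogeneous $u\ne0$, and $I=J\cap\mathcal O$ contains $uu^*\ne0$.

Suppose that $I$ vanishes at $\zeta\in\mathbb T$. For $p\in I$ we have
$$T_\lambda(p)\,u_{T_\lambda}u_{T_\lambda}^*=u_{T_\lambda}\,p\,u_{T_\lambda}^*\in I .$$
So $I$ vanishes at $v^\lambda\zeta$ whenever no wall through $\zeta$ separates $1$ and $T_\lambda$.

Choose a homomorphism $\log:K^\times\to\mathbb Q$ with $\log v=1$. A wall $v^kx^\chi=1$ through $\zeta$ has $\langle\chi,\log\zeta\rangle=-k\neq0$. It does not separate $1$ and $T_\lambda$ if $\langle\chi,\lambda\rangle$ has the same sign as $\langle\chi,\log\zeta\rangle$.

These finitely many conditions define an open cone containing $\log\zeta$. The points $v^\lambda\zeta$ with $\lambda\in\Lambda$ in this cone are Zariski dense. This contradicts $I\ne0$, so $I=\mathcal O$ and $J=B$.

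For the last statement, the left annihilator of a central torsion element is a nonzero two-sided ideal. ∎

For generic $A$, simplicity strengthens Lê's theorem that $S$ acts faithfully on $V$ [Le], and the closed case of the result of [Gu] that $S$ has no characters.

## 5. Two cohomological lemmas

Let $\theta_e=x_e\,\partial/\partial x_e$ and $\mathfrak t=\bigoplus K\theta_e$, so that $\operatorname{Der}F=F\otimes\mathfrak t$. The group $\Lambda$ acts trivially on $\mathfrak t$, and $s_e$ changes the sign of $\theta_e$ only.

For an $\mathcal O$-bimodule $M$, the Hochschild cohomology $H^j(\mathcal O,M)$ is the Koszul cohomology of the operators $x'_e-x_e$. It vanishes for $M=L_w$ with $w\neq1$. Hence
$$H^j(\mathcal O,L)=F\otimes\wedge^j\mathfrak t .$$
The class of a derivation $\mathcal O\to L$ is its component in $L_1$. Conjugation by $u_w$ induces the natural action of $w$.

If $\mathfrak o$ does not consist of mirrors, put $\Theta_{\mathfrak o}=\mathcal O_{\mathfrak o}\otimes\mathfrak t$. If $\mathfrak o$ consists of mirrors in the variable $x_e$, define $\Theta_{\mathfrak o}$ by also allowing the coefficient of $\theta_e$ to have simple poles along members of $\mathfrak o$.

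**Lemma 5.1.** *Let $M=B_{\mathfrak o}u_w^{-1}$ for some $w\in G$. The map $H^j(\mathcal O,M)\to H^j(\mathcal O,L)$ is injective for every $j$. For $j=1$ its image is $\Theta_{\mathfrak o}$.*

*Proof.* Suppose first that $\mathfrak o$ does not consist of mirrors. By (L3), $M$ is graded with degree $1$ part $\mathcal O_{\mathfrak o}$. For $w'\ne1$, the elements $w'(x_e)-x_e$ generate the unit ideal of $\mathcal O_{\mathfrak o}$, since $w'$ fixes no $D\in\mathfrak o$ pointwise. So only $\mathcal O_{\mathfrak o}$ contributes.

Suppose now that $\mathfrak o$ consists of mirrors. Then $M=B_{\mathfrak o}$ by (L4). We check the claim after localizing at each $D\in\mathfrak o$. Conjugating by some $u_{w'}$, we may assume that $D=\{x_e=\pm1\}$.

If $m_{e'}>0$, then $P_{m,e'}|_{x'=x}$ is a nonzero multiple of $(x_{e'}^2-v^{m_{e'}})(x_{e'}^2-v^{-m_{e'}})$. This is a unit of $\mathcal O_D$. So the $B_m$ with $m\ne0$ contribute nothing at $D$, and we may replace $B$ by $N$.

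The bimodule $N$ is a tensor product of copies of $K[x^{\pm1},x'^{\pm1}]/\big((x'-x)(x'-x^{-1})\big)$. In each factor, the kernel and cokernel of $x'-x$ are free of rank one over $K[x^{\pm1}]$. The kernel is generated by the identity operator. The cokernel is generated by the divided difference operator, whose $L_1$-component is $(x-x^{-1})^{-1}$.

By the Künneth formula, each $H^j(\mathcal O,N)$ is free over $\mathcal O$, so it injects into its localization $H^j(\mathcal O,L)$. The image of $H^1(\mathcal O,N)$ is $\bigoplus_{e'}\mathcal O\,\Delta_{e'}^{-1}\theta_{e'}$, which agrees with $\Theta_{\mathfrak o}$ at $D$. ∎

For $h\in K^E$, define a cocycle $\xi^h\in Z^1(G,\mathfrak t)$ by
$$\xi^h_{T_\lambda w}=\sum_eh_e\lambda_e\theta_e\qquad(w\in W).$$

**Lemma 5.2.**

(a) *We have $F^G=K$, $(F\otimes\mathfrak t)^G=(F\otimes\wedge^2\mathfrak t)^G=0$ and $H^1(G,\mathcal O)=H^2(G,\mathcal O)=0$. The map $h\mapsto[\xi^h]$ is an isomorphism $K^E\to H^1(G,\mathcal O\otimes\mathfrak t)$.*

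(b) *For $U=K$ or $U=\mathfrak t$, the following sequence is exact:*
$$\begin{aligned}0&\to H^1(G,\mathcal O\otimes U)\to H^1(G,F\otimes U)\to\bigoplus_{\mathfrak o}H^1\big(G,(F/\mathcal O_{\mathfrak o})\otimes U\big)\\&\to H^2(G,\mathcal O\otimes U)\to H^2(G,F\otimes U)\to\bigoplus_{\mathfrak o}H^2\big(G,(F/\mathcal O_{\mathfrak o})\otimes U\big).\end{aligned}$$

(c) *For every orbit, $H^1\big(G,\Theta_{\mathfrak o}/(\mathcal O_{\mathfrak o}\otimes\mathfrak t)\big)=0$.*

*Proof.* We have $H^i(G,-)=H^i(\Lambda,-)^W$, and these functors commute with direct sums.

(a) The $\Lambda$-orbits in $\mathbb T$ are Zariski dense, so $F^\Lambda=K$. Each nonconstant monomial spans a nontrivial character of $\Lambda$, so $H^i(\Lambda,\mathcal O)=\wedge^i\mathfrak t^*$. Now take $W$-invariants.

(b) Use the $G$-equivariant Cousin resolution $0\to\mathcal O\to C^0\to C^1\to\cdots$. Here $C^j$ is a direct sum indexed by the irreducible subvarieties $Z$ of codimension $j$. In particular $C^0=F$ and $C^1=\bigoplus_{\mathfrak o}F/\mathcal O_{\mathfrak o}$.

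Let $\Lambda_Z$ be the stabilizer of $Z$ in $\Lambda$. The Zariski closure of $v^{\Lambda_Z}$ has dimension $\operatorname{rk}\Lambda_Z$ and acts freely on $Z$. So there is a subgroup $\Lambda'\cong\mathbb Z^j$ of $\Lambda$ that meets $\Lambda_Z$ trivially.

The part of $C^j\otimes U$ indexed by the $\Lambda$-orbit of $Z$ is free over $K[\Lambda']$. Its $\Lambda'$-cohomology therefore vanishes below degree $j$. The Hochschild–Serre spectral sequence gives
$$H^i(G,C^j\otimes U)=0\qquad(i<j).$$

The cokernel of $(F/\mathcal O)\otimes U\to C^1\otimes U$ is resolved by $C^{\ge2}\otimes U$, so its $H^0$ and $H^1$ vanish. Hence this map is bijective on $H^0$ and $H^1$, and injective on $H^2$. Now use the long exact sequence of $\mathcal O\to F\to F/\mathcal O$.

(c) We may assume that $\mathfrak o$ consists of mirrors in the variable $x_e$. The module is $M=\bigoplus_{D\in\mathfrak o}M_D$, where $M_D$ consists of simple polar parts times $\theta_e$. The reflection in $D$ negates both factors, so it acts trivially on $M_D$. All these reflections lie in $s_e\langle T_{2e}\rangle$. So $s_e$ acts trivially on the space $\overline M$ of $T_{2e}$-coinvariants.

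We have $H^0(\langle T_{2e}\rangle,M)=0$ and $H^1(\langle T_{2e}\rangle,M)\cong\overline M$. Since $s_e$ inverts $T_{2e}$, it acts on this $H^1$ by $-1$. Thus $H^0$ and $H^1$ vanish for the normal subgroup $\langle s_e,T_{2e}\rangle$, and hence for $G$. ∎

## 6. The upper bounds

### 6.1 The centre and derivations

The centre of $B$ lies in $F^G=K$, so $HH^0(B)=K$.

Let $\delta$ be a derivation of $B$, extended to $L$ and to each $B_{\mathfrak o}$. Inner automorphisms act trivially on Hochschild cohomology. So the class of $\delta|_{\mathcal O}$ in $F\otimes\mathfrak t$ is $G$-invariant, hence zero.

By Lemma 5.1, $\delta-\operatorname{ad}z_{\mathfrak o}$ kills $\mathcal O$ for some $z_{\mathfrak o}\in B_{\mathfrak o}$. It then has the form $u_w\mapsto\phi^{\mathfrak o}_wu_w$ with $\phi^{\mathfrak o}\in Z^1(G,\mathcal O_{\mathfrak o})$.

The $z_{\mathfrak o}$ differ by elements of $F$, so $[\phi^{\mathfrak o}]\in H^1(G,F)$ is independent of $\mathfrak o$. This class vanishes by Lemma 5.2(a),(b). Thus $\delta=\operatorname{ad}z$ for some $z\in L$. The image of $z$ in $L/B$ is central, so $z\in B$ by Proposition 4.2. Therefore $HH^1(B)=0$.

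### 6.2 Frames

Let $\tilde B$ be a deformation of $B$ over $K[\epsilon]$, where $\epsilon^2=0$. The preimage of an Ore set of regular elements is again one, as is seen by applying the Ore condition twice. So we obtain deformations $\tilde B\subset\tilde B_{\mathfrak o}\subset\tilde L$ of $B\subset B_{\mathfrak o}\subset L$.

A *frame* is an algebra map $\iota:\mathcal O\to\tilde L$ lifting the inclusion. It extends uniquely to a $K[\epsilon]$-algebra map on $F[\epsilon]$. It is an *$\mathfrak o$-frame* if $\iota(\mathcal O)\subset\tilde B_{\mathfrak o}$.

The obstruction to a frame is the restriction of $[\tilde L]$ to $H^2(\mathcal O,L)$. It is $G$-invariant, hence zero by Lemma 5.2(a). By Lemma 5.1, an $\mathfrak o$-frame then exists for every $\mathfrak o$. Two frames differ by $\epsilon$ times a derivation $\mathcal O\to L$. Inner derivations correspond to conjugation by $1+\epsilon L$.

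Fix a frame. For any lift $\hat u$ of $u_w$, the map $p\mapsto\hat u\,\iota(w^{-1}p)\,\hat u^{-1}$ is another frame. Write it as $\iota+\epsilon\delta_w$, and let $\xi_w\in F\otimes\mathfrak t$ be the class of $\delta_w$. Then $\delta_w=\xi_w+\operatorname{ad}z$ for some $z\in L$. The lift $\tilde u_w=(1-\epsilon z)\hat u$ satisfies
$$\tilde u_w\,\iota(p)=\iota(\tilde wp)\,\tilde u_w,\qquad\text{where }\ \tilde w=(1+\epsilon\xi_w)\circ w .$$
Call such lifts *adapted*.

An element $z\in L$ with $[z,F]\subset F$ lies in $F$. So adapted lifts are unique up to $1+\epsilon F$, and
$$\tilde u_w\tilde u_{w'}=\iota\big(\tilde\sigma(w,w')\big)\,\tilde u_{ww'},\qquad\tilde\sigma=\sigma\,(1+\epsilon\rho),\quad\rho(w,w')\in F .$$
It follows that $w\mapsto\tilde w$ is an action of $G$, that $\xi\in Z^1(G,F\otimes\mathfrak t)$, and that $\tilde\sigma$ is a 2-cocycle for this action. Changing the frame by a derivation of class $\eta$ changes $\xi_w$ by $w\eta-\eta$.

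**Lemma 6.1.** *There is a unique $h\in K^E$ with $[\xi]=[\xi^h]$. For each $\mathfrak o$ there are an $\mathfrak o$-frame with $\xi=\xi^h$ and adapted lifts lying in $\tilde B_{\mathfrak o}$. For these, $\tilde\sigma$ takes values in $\mathcal O_{\mathfrak o}[\epsilon]$. The frame is unique up to conjugation by $1+\epsilon B_{\mathfrak o}$, and the lifts are then unique up to $1+\epsilon\mathcal O_{\mathfrak o}$.*

*Proof.* Take an $\mathfrak o$-frame and $\hat u\in\tilde B_{\mathfrak o}$. Then $\delta_w$ takes values in $B_{\mathfrak o}u_w^{-1}$, so $\xi_w\in\Theta_{\mathfrak o}$ by Lemma 5.1. By Lemma 5.2(c), the class $[\xi]$ maps to zero in $H^1(G,(F/\mathcal O_{\mathfrak o})\otimes\mathfrak t)$. This holds for every $\mathfrak o$, so Lemma 5.2(a),(b) give a unique $h$.

For our $\mathfrak o$-frame, write $\xi^h_w-\xi_w=w\eta-\eta$. The image of $\eta$ in $(F\otimes\mathfrak t)/\Theta_{\mathfrak o}$ is $\Lambda$-invariant and is supported on finitely many divisors. Every $\Lambda$-orbit of divisors is infinite, so $\eta\in\Theta_{\mathfrak o}$. By Lemma 5.1 we can therefore change the $\mathfrak o$-frame so that $\xi=\xi^h$.

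Now $\delta_w-\xi^h_w$ is a derivation into $B_{\mathfrak o}u_w^{-1}$ of class zero. By Lemma 5.1 it equals $\operatorname{ad}z$ with $z\in B_{\mathfrak o}u_w^{-1}$. Hence $(1-\epsilon z)\hat u\in\tilde B_{\mathfrak o}$.

The assertions about $\tilde\sigma$ and the uniqueness of the lifts follow from (L5). Two such frames differ by a derivation of $G$-invariant class, hence of class zero. This derivation is inner in $B_{\mathfrak o}$ by Lemma 5.1. ∎

### 6.3 The zeros on the walls

Let $\mathfrak o$ be an orbit of walls, and make the choices of Lemma 6.1. Put
$$\Omega(w_0,w_1,w_2)=\tilde w_0\big(\tilde\sigma(w_0^{-1}w_1,\,w_1^{-1}w_2)\big)\in\mathcal O_{\mathfrak o}[\epsilon].$$
The cocycle identity reads
$$\Omega(w_1,w_2,w_3)\,\Omega(w_0,w_1,w_3)=\Omega(w_0,w_2,w_3)\,\Omega(w_0,w_1,w_2).\tag{4}$$

Fix $D\in\mathfrak o$, label its two sides $+$ and $-$, and consider classes in $F[\epsilon]^\times/\mathcal O_D[\epsilon]^\times$. By Proposition 4.1, the class of $\Omega(w_0,w_1,w_2)$ is trivial unless the triple is *alternating*, meaning that its sides are $+-+$ or $-+-$.

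Apply (4) to quadruples with sides $++-+$, $+--+$ and $+-++$. This shows that the class of a $+-+$ triple is independent of each of its entries. The pattern $+-+-$ shows that $-+-$ triples have the same class.

So **all alternating triples have the same class**, which we call $\tilde D$. By Lemma 6.1 it depends only on $\tilde B$. By equivariance of $\Omega$, the automorphism $\tilde w$ carries $\tilde D$ to the class attached to $wD$.

**Lemma 6.2.** *All $h_e$ are equal; write $h\in K$ for their common value. Suppose that $h=0$, and let $D=D_y$ with $y=vx_ax_bx_c$. If $g\ge3$, then $\tilde D$ is the class of $y-1$. If $g=2$, then $\tilde D$ is the class of $(y-1)^2+\epsilon\kappa y$ for a unique $\kappa\in K$.*

*Proof.* Let $F'=K(x_e:e\ne c)$, so that $\mathcal O_D=F'[y]_{(y-1)}$. The class $\tilde D$ has a unique representative
$$(y-1)^r\Big(1+\epsilon\Big(\frac{\kappa_1}{y-1}+\frac{\kappa_2}{(y-1)^2}\Big)\Big),\qquad\kappa_1,\kappa_2\in F',$$
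with $\kappa_2=0$ if $r=1$.

If $\lambda_a+\lambda_b+\lambda_c=0$, then $T_\lambda$ fixes $y$. Invariance of $\tilde D$ under $\tilde T_\lambda$ gives
$$T_\lambda\kappa_1-\kappa_1=-r(h_a\lambda_a+h_b\lambda_b+h_c\lambda_c),\qquad T_\lambda\kappa_2=\kappa_2 .$$
Expand $\kappa_1$ as an iterated Laurent series. The shift $T_\lambda$ preserves its constant term, so the constant on the right of the first equation is zero.

Taking $\lambda=2a-2c$ and $\lambda=2b-2c$ gives $h_a=h_b=h_c$. As $\Gamma$ is connected, all $h_e$ agree. The $\kappa_j$ are now invariant under shifts that rescale the variables of $F'$ independently by $v^2$. Hence $\kappa_j\in K$.

Suppose that $h=0$. The element $T_{2c}s_as_bs_c$ sends $y$ to $y^{-1}$, so it fixes $\tilde D$. Modulo $\mathcal O_D$ we have
$$\frac1{y^{-1}-1}\equiv-\frac1{y-1},\qquad\frac1{(y^{-1}-1)^2}\equiv\frac1{(y-1)^2}+\frac2{y-1}.$$
So invariance means that $\kappa_1=\kappa_2$. For $r=1$ both vanish. For $r=2$ their common value is $\kappa$. ∎

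Every orbit of walls contains a wall of the form used in Lemma 6.2. For $g=2$ there is only one such orbit.

Frames and adapted lifts pass to Baer sums and scalar multiples of deformations, and $\xi$ and $\rho$ behave linearly under these operations. So we have linear maps
$$h:HH^2(B)\to K,\qquad\text{and for }g=2,\quad\kappa:\ker h\to K .$$

### 6.4 The invariants are complete

**Proposition 6.3.** *Suppose that $h=0$, and also that $\kappa=0$ if $g=2$. Then $\tilde B$ is trivial.*

*Proof.* **Step 1: $\tilde L$ is trivial.** For each $\mathfrak o$ make the choices of Lemma 6.1. Since $\xi=0$, they give a cocycle $\rho^{\mathfrak o}\in Z^2(G,F)$.

This cocycle takes values in $\mathcal O_{\mathfrak o}$. If $\mathfrak o$ does not consist of walls, this holds because $\sigma$ is a unit of $\mathcal O_{\mathfrak o}$. For walls it follows from Lemma 6.2 and the equivariance of $\tilde D$.

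All frames with $\xi=0$ are conjugate, since $(F\otimes\mathfrak t)^G=0$. So $[\rho^{\mathfrak o}]\in H^2(G,F)$ is independent of $\mathfrak o$. It vanishes by Lemma 5.2(a),(b). Rescaling the adapted lifts of one frame so that $\rho=0$ gives an identification $\tilde L=L[\epsilon]$.

**Step 2: normalization along each orbit.** The algebra $\tilde B$ is finitely generated, so $\tilde B_{\mathfrak o}=B_{\mathfrak o}[\epsilon]$ for almost all $\mathfrak o$. For these orbits, use the standard frame and the lifts $u_w$.

For every $\mathfrak o$, choose $z_{\mathfrak o}\in L$ such that conjugation by $1+\epsilon z_{\mathfrak o}$ takes the chosen $\mathfrak o$-frame to the standard frame. It takes $\tilde u_w$ to $(1+\epsilon\phi^{\mathfrak o}_w)u_w$, where $\phi^{\mathfrak o}_w\in F$ and $d\phi^{\mathfrak o}=\rho^{\mathfrak o}$. We may take $z_{\mathfrak o}=0$ and $\phi^{\mathfrak o}=0$ for almost all $\mathfrak o$.

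Thus $(\phi^{\mathfrak o})$ is a 1-cocycle with values in $\bigoplus F/\mathcal O_{\mathfrak o}$. By Lemma 5.2(a),(b), there are $\phi\in Z^1(G,F)$ and $p_{\mathfrak o}\in F$, almost all zero, such that
$$\phi^{\mathfrak o}_w\equiv\phi_w+wp_{\mathfrak o}-p_{\mathfrak o}\pmod{\mathcal O_{\mathfrak o}}.$$
Change the identification $\tilde L=L[\epsilon]$ by the automorphism that fixes $F$ and sends $u_w$ to $(1-\epsilon\phi_w)u_w$. Replace $z_{\mathfrak o}$ by $z_{\mathfrak o}+p_{\mathfrak o}$. Now all $\phi^{\mathfrak o}_w$ lie in $\mathcal O_{\mathfrak o}$. So the algebra
$$B'_{\mathfrak o}=(1+\epsilon z_{\mathfrak o})\,\tilde B_{\mathfrak o}\,(1-\epsilon z_{\mathfrak o})$$
contains $\mathcal O_{\mathfrak o}$ and every $u_w$.

**Step 3: $B'_{\mathfrak o}=B_{\mathfrak o}[\epsilon]$.** The algebra $B'_{\mathfrak o}$ is the graph of a derivation $\delta:B_{\mathfrak o}\to L/B_{\mathfrak o}$. This derivation kills $\mathcal O_{\mathfrak o}$ and all $u_w$, in particular the $s_e$.

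Put $z=\delta(\partial_e)$. The relation $\partial_e\Delta_e=1+s_e$ gives $z\Delta_e=0$, hence $z(1-s_e)=z\Delta_e\partial_e=0$. The relation $\partial_es_e=-\partial_e$ gives $z(1+s_e)=0$. So $z=0$, and $\delta=0$ by (L2).

**Step 4: gluing.** Likewise, $\tilde B\subset L[\epsilon]$ is the graph of a derivation $\delta:B\to L/B$. Step 3 says that
$$\delta+\operatorname{ad}z_{\mathfrak o}\equiv0\pmod{B_{\mathfrak o}}\qquad\text{for all }\mathfrak o .$$
So $(z_{\mathfrak o})$ is central in the cokernel of the map in (L1). This cokernel is a torsion bimodule. By Proposition 4.2, there is $z\in L$ with $z\equiv z_{\mathfrak o}\pmod{B_{\mathfrak o}}$ for all $\mathfrak o$.

By (L1), $\delta=-\operatorname{ad}z$. Hence $(1+\epsilon z)\tilde B(1-\epsilon z)=B[\epsilon]$. ∎

Therefore $\dim HH^2(S)\le1$ for $g\ge3$, and $\dim HH^2(S)\le2$ for $g=2$.

## 7. The two deformations

### Varying $A$

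Take the skein algebra over $K[\epsilon]$ with parameter $A(1+\epsilon)$. Lemma 2.2 and the definitions of $B$ and $\pi_f$ apply with $\tilde v=v(1+2\epsilon)$ in place of $v$.

The resulting $\tilde B$ contains $N[\epsilon]$, and $\tilde\pi_fx_e=\tilde v^{(m_f)_e}x_e\tilde\pi_f$. For the evident frame we get $\xi_w=0$ for $w\in W$, and $\xi_{T_{m_f}}=2\sum_{e\in f}\theta_e$. So this class has $h=2\neq0$, which proves Theorem A for $g\ge3$.

### Varying $\tau$

Let $g=2$, $E=\{a,b,c\}$, $f=\{a,b\}$ and $m=m_f$. Put $\mu=(t/q)^{1/2}$, so that $\tau=\mu+\mu^{-1}$. Define
$$\Phi_\mu=\mu vx_ax_b+(\mu vx_ax_b)^{-1}-x_c-x_c^{-1},\qquad\hat O_{ab}=\sum_{w\in W_f}w\,\frac{\Phi_\mu}{\Delta_f}\,T_m\,w^{-1}.$$
The genus two DAHA is the algebra of operators on $R$ generated by the three $x_e+x_e^{-1}$ and by $\hat O_{ab},\hat O_{bc},\hat O_{ac}$. We use two results, in which $A$ and $t$ are indeterminates.

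**(i)** [Ar, Definition 1 and §5] Over $\mathbb C(A,t^{1/4})$, this algebra has a presentation with coefficients in $\mathbb Q(A)[\tau]$. Its generators are the six operators and nine of their iterated $q$-commutators. It has a basis of monomials in these generators, with structure constants in $\mathbb C[A^{\pm1},t^{\pm1/4}]$. The same monomials form a basis at $t=q$.

**(ii)** [CS, Theorem 5.10 and Corollary 5.11] At $t=q$ the algebra is the generic skein algebra. The six operators correspond to the negatives of the three curves $\alpha_e$ and the three components of $\Sigma_2\cap\mathbb R^2$.

A mapping class exchanges the two triples of curves in (ii). So we may take $\alpha_e=-(x_e+x_e^{-1})$ and $\beta_f=-\hat O_{ab}$.

By (i), the structure constants lie in
$$\mathbb Q(A,\tau)\cap\mathbb C[A^{\pm1},t^{\pm1/4}]=\mathbb Q[A^{\pm1},\tau].$$
Let $\Bbbk=\mathbb Q[A^{\pm1},(A^8-1)^{-1}]$. The $\Bbbk[\tau]$-algebra $\mathcal A$ generated by the six operators is then free on the monomial basis. We define $\mathcal A_{A',\tau}$ by base change from $\mathcal A$.

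By (i) and (ii), $\mathcal A/(\tau-2)$ is the $\Bbbk$-subalgebra of the generic skein algebra generated by the six curves. By Lemma 2.1, this is the skein algebra over $\Bbbk$. So $\mathcal A_{A,2}=S$ for every $A\in K^\times$ that is not a root of unity.

The matrix algebra $\mathcal O\otimes_R\mathcal A\otimes_R\mathcal O$ acts faithfully on Laurent polynomials over the generic ground field. The element $p\otimes z\otimes p'$ acts as $p\circ z\circ\partial\circ p'$.

Put $\pi=Q_f\cdot(1\otimes(-\hat O_{ab})\otimes1)$, which specializes to $\pi_f$. The $T_m$-component of $\hat O_{ab}\circ\partial$ is $\Phi_\mu\Delta_f^{-1}T_m\Delta^{-1}$. As in (3), it follows that $\pi$ acts as $-\Phi_\mu T_m$. With $y_\pm=vx_ax_bx_c^{\pm1}$, this gives
$$\pi p=T_m(p)\,\pi,\qquad(\pi s_as_b)^2=\Phi_\mu\Phi_{\mu^{-1}}=\prod_\pm\big(y_\pm+y_\pm^{-1}-\tau\big).\tag{5}$$
By faithfulness these identities hold over $\Bbbk[\tau]$, and so in every specialization.

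Fix $A\in K$ and set $\tau=2+\epsilon$. The first identity in (5), for each face, shows that the evident frame has $\xi=0$. So $h=0$.

Let $\omega=T_ms_as_b$. Then $\omega^2=1$, and $\pi s_as_b\in\tilde B$ is an adapted lift of $u_\omega=\pi_fs_as_b$. The triple $(1,\omega,1)$ is alternating for $D=D_{y_+}$. By the second identity in (5), $\tilde D$ is the class of $(y_+-1)^2-\epsilon y_+$. So $\kappa=-1$.

The variations of $A$ and $\tau$ are therefore linearly independent. This completes the proof of Theorem A. ∎

## 8. Proof of Theorem B

Suppose first that $C$ is Artinian. We argue by induction on its length. Choose a nonzero ideal $I\subset C$ with $\mathfrak mI=0$.

Every self-equivalence of a deformation over $C$ is conjugation by a unit congruent to $1$. Indeed, by induction we may assume that it is the identity modulo $I$. It then differs from the identity by an element of $\operatorname{Der}(S)\otimes I$, which is inner because $HH^1(S)=0$. In particular, self-equivalences lift along every extension of a deformation.

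It follows that the equivalence classes of extensions to $C$ of a given deformation over $C/I$, when any exist, form a torsor under $HH^2(S)\otimes I$.

The lifts from $C/I$ to $C$ of the parameters $A'$, respectively $(A',\tau)$, form a torsor under $I$, respectively $I\oplus I$. By Theorem A, passing from parameters to deformations is an isomorphism of these torsors. This proves existence and uniqueness over $C$.

For general $C$, pass to the limit over the $C/\mathfrak m^n$. The equivalences can be chosen compatibly because self-equivalences lift. ∎
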